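\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\hh}{{\mathbb H}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\End}{{\mathit End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\NL}{{\rm NL}}
\newcommand{\obs}{{\rm obs}}

\begin{document}

\title[Special components]{Special Noether--Lefschetz components and canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14C22; Secondary 14D07, 14J60, 14J70}

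\keywords{Noether--Lefschetz locus, Surface, Canonical curve, Instanton bundle, Obstruction}

\begin{abstract}
Green and Ciliberto conjectured that on a special component of the Noether--Lefschetz
locus of surfaces of degree $d$ in $\pp^3$, the extra class is supported on a canonical
curve. We prove this for all components, reduced or not, of codimension at most
$d^3/1500$, so these components are finite in number. In the other direction, we construct
generically reduced special components on which it fails, in every degree $d\geq 9$ and with
codimension at most $d^3/8+O(d^2)$.
\end{abstract}

\maketitle

\section{Introduction}

The Noether--Lefschetz locus $\NL_d$ parametrizes the smooth complex surfaces
$X\subset \pp^3$ of degree $d\geq 5$ whose Picard number is at least two. It has countably many
irreducible components. By the work of Green and Voisin their codimensions lie between
$d-3$ and $p_g=\binom{d-1}{3}$ (see \cite{Green} \cite{VoisinBook}). Those of codimension
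$p_g$ are dense in the space of surfaces \cite{CHM}. The others are called {\em special}.
Their union is not Zariski dense \cite{BKU}, but they are well understood only near the bottom
of the range of codimensions.

The purpose of this paper is to find out how far the simplest explanation for special
components remains valid.

A class $\lambda$ stays algebraic in a deformation of $X$ when its periods against the $p_g$
holomorphic $2$-forms vanish. If $\lambda$ is a combination of the hyperplane class and of components
of a canonical curve, then the differentials of these $p_g$ equations are dependent.
The conjecture of Green and Ciliberto (see \cite{Maclean}) says that on any special component the class is
supported on a canonical curve in this way. It would imply the conjecture of Harris
\cite[p.~301]{Green} that there are finitely many special components in each degree.

Voisin showed that for $d=5$ the special components come from lines and conics
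\cite{Voisin89}, and that for $d=6,7$ there are finitely many reduced special components
\cite{Voisin90}. She then disproved both conjectures for sufficiently large $d$ divisible by $4$, by pulling
back quartic surfaces \cite{Voisin91}. Two kinds of positive results followed.
Otwinowska \cite{Otw03} \cite{Otw04} proved that if the codimension is at most $bd$, with
$d\geq C_{\varepsilon}b^8$, then the class is supported on a curve of degree at most
$(1+\varepsilon)b$. This covers codimensions up to the order of $d^{9/8}$, whereas $p_g\sim d^3/6$.
Maclean \cite{Maclean} used a second-order invariant to prove a weak form of the conjecture for
reduced components, under a bound on the codimension. Two questions remain. Up to which
codimension does the conjecture hold for arbitrary components? And does it hold for all reduced ones?

We answer the first question up to a constant factor, and the second in the negative.

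Theorem \ref{small} says that on any component of codimension $c\leq d^3/1500$,
every divisor class of the very general surface is supported on its intersection with a surface of degree at most
$(600c)^{1/3}$. No reducedness is assumed. Thus the conjectures of Green--Ciliberto and of
Harris both hold in codimension up to $p_g/250$ (Corollary \ref{harris}).

The proof looks for a form $A$ of small degree such that $\lambda$ stays algebraic on all the
surfaces $F+sA=0$, where $F$ is the equation of $X$. There is an obstruction at each order in $s$.
When one of them vanishes along the component, the next one kills the ideal generated by the tangent
space of the reduced component. This principle is due to Voisin \cite{Voisin89} and Otwinowska
\cite[Proposition 1]{Otw04}. What we add is to regard the obstructions as homogeneous equations in
the unknown $A$. Macaulay's theorem shows that there are fewer than $100c$ of these equations in all, so they
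have a common solution. This avoids any analysis of base loci or of regularity. On the other hand it does not give
Otwinowska's precise bound for the degree of the curve.

Theorem \ref{nine} gives, for every $d\geq 9$, a generically reduced component of codimension
$p_g-(d-8)$ such that on its general surface, every component of every canonical curve is a complete
intersection. For $d=9$ the surface is defined by the determinant of a general map
$$
E_1(-4)\oplus \Oo(-1)\rightarrow \Oo^{3},
$$
where $E_1$ is a null-correlation bundle.

Using instanton bundles of higher charge, Theorem \ref{large} gives such components with codimension at most
$d^3/8+O(d^2)$, that is about $\frac34p_g$. So the first codimension in which the conjecture fails is of order
exactly $d^3$.

Determinantal components coming from sums of line bundles are studied in \cite{LLV}, and other components of
prescribed codimension are constructed in \cite{CL}. The reason for using instanton bundles can be seen from
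the obstruction space $\Ext^2(L,L)$ of the cokernel $L$ of a map $P\rightarrow Q$. Its dual
is built from twisted maps $P\rightarrow Q(-4)$ and twisted extensions. A twisted map factoring through a line
bundle tends to produce a reducible canonical curve. Our bundles have twisted maps or extensions, but
no such factorization.

We leave open the degrees $6$, $7$ and $8$, as well as the value of the best constant. For computations
concerning the conjecture of Harris in degree $8$, see \cite{Movasati}.

\section{Obstructions for a Hodge class on a surface}

Let $S=\bigoplus S_j=\cc[x_0,\ldots ,x_3]$. Fix $d\geq 5$, and let $U\subset S_d$ be the open set of forms $F$
defining a smooth surface $X_F$. The hyperplane class is denoted by $H$. Codimensions are taken in $U$.
A {\em component} of $\NL_d\subset U$ is a maximal irreducible closed subvariety of $U$ contained in $\NL_d$.

We recall some standard facts from \cite[Chapters 5, 6]{VoisinBook}. Let $F_0\in U$ and let
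$\lambda\in H^2(X_{F_0},\qq)$ be a nonzero primitive class. Let $\tau$ be the tube over a cycle dual to $\lambda$. It is a
$3$-cycle in $\pp^3-X_F$ for all $F$ near $F_0$. Put
$\Omega=\sum (-1)^ix_i\,dx_0\wedge\cdots\widehat{dx_i}\cdots\wedge dx_3$.
The locus $\NL(\lambda)$ where $\lambda$ has type $(1,1)$ is the analytic subspace of a neighborhood of $F_0$
defined by
\begin{equation}
\label{periods}
\int_{\tau}\frac{R\,\Omega}{F}=0\qquad (R\in S_{d-4}).
\end{equation}
Each of its branches is a branch of an algebraic subvariety contained in $\NL_d$. Conversely, by Baire's theorem, each branch
of a subvariety contained in $\NL_d$ lies in some $\NL(\lambda)$. If $\lambda$ is the primitive part of the class of a
line bundle $L$, the Zariski tangent space to $\NL(\lambda)$ consists of the $G\in S_d$ such that $L$ extends to the
first-order deformation $F_0+\epsilon G=0$. A component whose very general surface has Picard number two is
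{\em generically reduced} if the corresponding space $\NL(\lambda)$ is smooth at its general point.

Say that a class is {\em supported on} a nonzero form $A\in S_e$, $0<e<d$, if it is a rational combination of $H$ and of the
irreducible components of $X_F\cap\{A=0\}$. Let $Z_e\subset \NL_d$ be the set of $F$ for which $X_F$ has an effective
divisor $D$, not proportional to $H$ in cohomology, with $eH-D$ effective. Equivalently, some nonzero primitive class is
supported on a form of degree $e$. These sets increase with $e$. The Green--Ciliberto conjecture predicts that all special
components lie in $Z_{d-4}$.

\begin{lemma}
\label{closed}
The set $Z_e$ is Zariski closed in $U$.
\end{lemma}
\begin{proof}
Effective divisors of degree $\leq ed$ on the smooth surfaces $X_F$ are parametrized by a scheme proper over $U$.
By the Hodge index theorem, $D$ is proportional to $H$ if and only if $dD^2=(D\cdot H)^2$, which is an open and closed
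condition. The condition $h^0(eH-D)>0$ is closed.
\end{proof}

\subsection{The obstructions corresponding to a form $A$}

Fix $e$ with $0<e\leq d-4$ and put $k=d-e$. For $A\in S_e$ and $m\geq 0$, define a linear form on $S_{d-4+mk}$ by
$$
\obs_m(F,A)(R):=\int_{\tau}\frac{A^mR\,\Omega}{F^{m+1}}.
$$
It is holomorphic in $F$, and homogeneous of degree $m$ in $A$. The equations \eqref{periods} say that $\obs_0=0$.
For small $s\in S_k$ and $R\in S_{d-4}$, the geometric series gives
\begin{equation}
\label{taylor}
\int_{\tau}\frac{R\,\Omega}{F+sA}=\sum_{m\geq 0}(-1)^m\obs_m(F,A)(s^mR).
\end{equation}
The next lemma is the form of \cite[Proposition 1]{Otw04} which we need.

\begin{lemma}
\label{derive}
Let $M$ be a locally closed complex submanifold of the neighborhood of $F_0$, and let $A:M\rightarrow S_e$ be holomorphic.
Suppose $\obs_m(F,A(F))=0$ for all $F\in M$. Then for all $F\in M$, the linear form $\obs_{m+1}(F,A(F))$ vanishes on
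$T_FM\cdot S_{(m+1)k-4}$.
\end{lemma}
\begin{proof}
Fix $F_1\in M$, $G\in T_{F_1}M\subset S_d$ and $R\in S_{(m+1)k-4}$. Put $A_1=A(F_1)$ and let $\dot A$ be the derivative of $A$ along $G$.
The function $F\mapsto\obs_m(F,A(F))(A_1R)$ is zero on $M$. Differentiating it along $G$ gives
$$
m\int_{\tau}\frac{A_1^m\dot AR\,\Omega}{F_1^{m+1}}-(m+1)\int_{\tau}\frac{A_1^{m+1}GR\,\Omega}{F_1^{m+2}}=0.
$$
The first integral is $\obs_m(F_1,A_1)(\dot AR)=0$, and the second is $\obs_{m+1}(F_1,A_1)(GR)$.
\end{proof}

\section{The case of a fixed base curve}

Here we determine which classes stay algebraic on all the surfaces $F+sA=0$.
Noether--Lefschetz theorems with a base locus are given in \cite{BrevikNollet} and used in \cite{Otw04}. There the ideal of the base
locus is generated in degree less than $d$. Ours has $F$ as a generator, and $A$ is arbitrary, so we give a proof.

We use the following theorem of Brylinski \cite{Brylinski}, see also \cite[Chapter IV]{KW}. Let $p,q$ be the projections
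of the incidence variety to $\pp^{\nu}$ and to the dual projective space, $\nu\geq 2$. Then the Radon transform
$$
K\mapsto {}^p\!H^0\big(Rq_{\ast}p^{\ast}K[\nu-1]\big)
$$
induces an equivalence between the categories of perverse sheaves on the two spaces, each taken modulo the constant ones.
In particular the transform of a simple perverse sheaf has at most one nonconstant simple constituent.

\begin{proposition}
\label{base}
Let $F\in U$, $X=X_F$, and $0\neq A\in S_e$ with $0<e<d$. Let $\Lambda\subset H^2(X,\zz)$ be the subgroup generated by $H$ and the
irreducible components of $X\cap\{A=0\}$. A class $\ell\in H^2(X,\zz)$ has type $(1,1)$ on $X_{F+sA}$ for all small
$s\in S_{d-e}$, if and only if $\ell\in\Lambda$. In particular $H^2(X,\zz)/\Lambda$ is torsion-free.
\end{proposition}
\begin{proof}
The curves in question lie on all the $X_{F+sA}$, which gives one implication. For the other, put $k=d-e$. Let
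$\Theta\subset S_k$ be the Zariski open set of $s$ for which $X_{F+sA}$ is smooth, and let $V$ be the local system on $\Theta$ with
fibers $H^2(X_{F+sA},\qq)$. Let $N\subset H^2(X,\qq)$ consist of the classes which have type $(1,1)$ for all small $s$.
By analytic continuation they keep this type along every path in $\Theta$, so $N$ is a sub-local system. By the Hodge index theorem
$V=N\oplus N^{\perp}$. Recall that $V$ is semisimple \cite[4.2.6]{Deligne}. We first show that $N$ is constant.

The weighted projective space $\pp(1,1,1,1,k)$, with last coordinate $z$, is embedded by $\Oo(k)$ in a space $\pp^{\nu}$ as the cone over
the $k$-th Veronese variety. It contains the irreducible threefold
$$
Y=\{F+zA=0\}.
$$
The hyperplanes which miss the vertex are given by $z=s$ with $s\in S_k$, and they cut out the surfaces $X_{F+sA}$ on $Y$.
If $s\in\Theta$ this section is a smooth Cartier divisor, so it lies in the smooth locus of $Y$. Hence the Radon transform of the
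intersection complex of $Y$ restricts on $\Theta$ to $V_{\cc}[\nu]$. The restriction of a simple perverse sheaf to an open set is simple or zero.
By Brylinski's theorem, $V_{\cc}$ therefore has at most one nontrivial irreducible summand.

The total space of the family over $\Theta$ is rational, since over $\{A\neq 0\}\subset\pp^3$ it is open in a bundle of affine spaces.
By the theorem of the fixed part \cite[4.1.1]{Deligne}, there are no nonzero invariant classes of type $(2,0)$.
But $N^{\perp}_{\cc}$ contains $H^{2,0}(X)\neq 0$. So the nontrivial summand lies in $N^{\perp}_{\cc}$, and $N$ is constant.

Choose $s_0\in S_k$ such that $\Gamma=X\cap\{s_0=0\}$ is smooth and irreducible. Let $X_K$ be the surface $F+ts_0A=0$ over
$K=\cc(t)$. An integral class $\ell\in N$ is algebraic and monodromy invariant along this pencil, so it defines a Galois invariant element of
$\Pic(X_{\overline K})$. Any point of $\Gamma$ is a $K$-point of $X_K$, so this element comes from $\Pic(X_K)$.
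Now the complement of the base curve in $X_K$ is the generic fiber of
$$
-F/(s_0A):\pp^3-\{s_0A=0\}\rightarrow {\mathbb A}^1 ,
$$
so its Picard group is a quotient of $\Pic(\pp^3)$. Thus $\Pic(X_K)$ is generated by $H$, by $\Gamma$, and by the components of
$X\cap\{A=0\}$. The class of $\Gamma$ is $kH$. Specializing to $t=0$ we get $\ell\in\Lambda$.

For the last statement, note that a class has type $(1,1)$ as soon as a nonzero multiple does.
\end{proof}

\section{Components of small codimension}

We count the equations $\obs_m(F,A)=0$ using an estimate which is proved in \S\ref{appendix}: if $T\subset S_d$ is a subspace of codimension
$c\leq d^3/1500$, then
\begin{equation}
\label{growth}
\dim\big(S_j/T\cdot S_{j-d}\big)\leq c\left(\frac{j}{0.99\,d}\right)^2\qquad\mbox{for all }j\geq d.
\end{equation}

\begin{lemma}
\label{count}
Let $F\in U$. Let $T\subset S_d$ be a subspace of codimension $c$, with $0<c\leq d^3/1500$, containing all the
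$x_i\,\partial F/\partial x_j$. Suppose $k\geq\max(4,d/4)$, and for $m\geq 1$ let $h_m$ be the codimension of
$T\cdot S_{mk-4}$ in $S_{d-4+mk}$. Then $\sum_{m\geq 1}h_m<100c$.
\end{lemma}
\begin{proof}
Put $j_m=d-4+mk$. The four partial derivatives of $F$ form a regular sequence, so they generate $S_j$ for $j>4d-8$. Hence
$h_m=0$ if $j_m>4d-8$. The remaining numbers $j_m/d$ lie in the interval $[1,4]$ and are at least $1/4$ apart. By \eqref{growth},
$$
\sum_mh_m\leq\frac{c}{(0.99)^2}\sum_{i=4}^{16}\Big(\frac i4\Big)^2=\frac{92.625}{0.9801}\,c<100c.
$$
\end{proof}

\begin{theorem}
\label{small}
Let $\Sigma$ be a component of $\NL_d$ of codimension $c\leq d^3/1500$, and put
$e=\lfloor(600c)^{1/3}\rfloor$. Then $e\leq d-4$, and for very general $F\in\Sigma$ each class in $\Pic(X_F)$ is supported on a form of degree $e$.
In particular it is supported on a canonical curve.
\end{theorem}
\begin{proof}
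We have $e\leq(2/5)^{1/3}d<3d/4$, so $k=d-e>d/4$. Since $c\geq 1$ we have $d\geq 12$, so $k\geq 4$. Also
\begin{equation}
\label{enough}
\dim S_e>(e+1)^3/6>100c .
\end{equation}

Give $\Sigma$ its reduced structure. A very general point $F_0$ has a connected smooth neighborhood $M\subset\Sigma$ along which every class
of $\Pic(X_{F_0})$ stays of type $(1,1)$, and on which the spaces $T_FM\cdot S_{j-d}$ have constant dimension for $d\leq j\leq 4d-8$.
The connected group $GL_4$ preserves $\Sigma$, so $T_FM$ contains the $x_i\,\partial F/\partial x_j$. Lemma \ref{count} applies, with numbers
$h_m$ which are independent of $F\in M$. By \eqref{enough},
\begin{equation}
\label{room}
\sum_{m\geq 1}h_m\leq\dim S_e-1 .
\end{equation}

Let $\ell\in\Pic(X_{F_0})$ have primitive part $\lambda\neq 0$, and shrink $M$ so that the $\obs_m$ are defined on it.
Let $|S_e|$ be the projective space of lines in $S_e$. We construct irreducible closed analytic subsets
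$$
M\times|S_e|=W_0\supset W_1\supset W_2\supset\cdots
$$
such that $W_m$ maps onto $M$, has codimension at most $h_1+\cdots+h_m$, and satisfies $\obs_m|_{W_m}=0$.
For $m=0$ the last condition holds because $M\subset\NL(\lambda)$.

Suppose $W_m$ is given. It has a dense open subset which is smooth and on which the projection to $M$ is a submersion. There is a local holomorphic
section through each point $(F,A)$ of this subset. By Lemma \ref{derive}, $\obs_{m+1}(F,A)$ annihilates $T_FM\cdot S_{(m+1)k-4}$ at these points, and
by continuity the same is true everywhere on $W_m$. The annihilators of these spaces form a vector bundle $B$ of rank $h_{m+1}$ on $M$. So the restriction of
$\obs_{m+1}$ to $W_m$ is a section of $B\boxtimes\Oo(m+1)$.

Let $W'$ be the zero set of this section. Its irreducible components have codimension at most $h_{m+1}$ in $W_m$. By \eqref{room}, each fiber of
$W_m\rightarrow M$ is a nonempty projective variety of dimension at least $h_{m+1}$. In this fiber $W'$ is defined by $h_{m+1}$ homogeneous equations of positive degree,
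which have a common zero. Thus $W'$ maps onto $M$. It has countably many irreducible components, and their images are closed analytic subsets
by the proper mapping theorem. One of them must map onto $M$, and we take it for $W_{m+1}$.

The sequence is stationary because $h_m=0$ for large $m$. So there is a nonzero $A\in S_e$ with $\obs_m(F_0,A)=0$ for all $m\geq 0$.
By \eqref{taylor}, $\ell$ has type $(1,1)$ on $X_{F_0+sA}$ for all small $s$. Proposition \ref{base} now says that $\ell$ is supported on $A$.
\end{proof}

\begin{corollary}
\label{harris}
For each $d$, only finitely many components of $\NL_d$ have codimension at most $d^3/1500$. This includes all those of codimension at most $p_g/250$.
\end{corollary}
\begin{proof}
By Theorem \ref{small} and Lemma \ref{closed}, such a component lies in the closed subset $Z_{d-4}\subset\NL_d$. By maximality it is one of the
irreducible components of $Z_{d-4}$. Finally $p_g\leq d^3/6$.
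\end{proof}

\section{Examples of families for $d\geq 9$}

In this section $\Oo=\Oo_{\pp^3}$. Recall that a $0$-regular bundle is globally generated, and that a tensor product of $0$-regular bundles on $\pp^3$ is
$0$-regular \cite[\S 1.8]{Lazarsfeld}.

\subsection{The bundles}

Hartshorne and Hirschowitz \cite{HH} construct, for each $c_2>0$, a rank two bundle $E$ on $\pp^3$ with $c_1=0$ such that every twist $E(j)$ has at most
one nonzero cohomology group. It is a general deformation of a bundle associated to $c_2+1$ disjoint lines, and like that bundle it satisfies
$H^2(\End(E))=0$; see also \cite{Hartshorne}.

For $n\geq 1$ with $n\not\equiv 2\bmod 3$, let $E_n$ be such a bundle with $c_2=n(n+2)/3$. Thus $E_1$ is a null-correlation bundle.
We have $E_n^{\ast}\cong E_n$ and
$$
\chi(E_n(j))=\tfrac13(j+2)\big((j+1)(j+3)-n(n+2)\big),
$$
so $E_n(n-1)$ and $E_n(-2)$ have no cohomology. In particular $E_n$ is stable. The restriction of $E_n(-1)$ to a plane has no sections, because
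$H^0(E_n(-1))=H^1(E_n(-2))=0$. Hence $H^1(E_n(j-1))$ injects into $H^1(E_n(j))$ for $j\leq -1$. With Serre duality we obtain
\begin{equation}
\label{vanish}
\begin{array}{ll}
H^0(E_n(j))=0\mbox{ for }j\leq n-1,\quad & H^1(E_n(j))=0\mbox{ for }j\leq -2,\\[2pt]
H^2(E_n(j))=0\mbox{ for }j\geq -2, & H^3(E_n(j))=0\mbox{ for }j\geq -n-3.
\end{array}
\end{equation}
It follows that $E_n(n)$ is $0$-regular, so also $H^1(E_n(j))=0$ for $j\geq n-1$.

We consider pairs of bundles $P,Q$ of the same rank $r$, of the following two types. Put $d=c_1(Q)-c_1(P)$.
\newline
(i)---For $m\geq 1$,
$$
P=E_1(-4)\oplus\Oo(-1)^m,\qquad Q=\Oo^{m+2},\qquad d=m+8 .
$$
(ii)---For $n,n'\geq 3$, neither congruent to $2$ modulo $3$, and $\varepsilon\in\{0,1\}$,
$$
P=E_n(-n-3)\oplus\Oo(-3)^{\varepsilon},\qquad Q=E_{n'}(n')\oplus\Oo^{\varepsilon},\qquad d=2(n+n')+6+3\varepsilon .
$$

\begin{lemma}
\label{props}
In both cases:
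\newline
(a)---$P^{\ast}(-1)$ and $Q$ are $0$-regular, and $H^i(P^{\ast}\otimes Q)=0$ for $i>0$;
\newline
(b)---$H^1(P^{\ast}\otimes Q(-4))=0$;
\newline
(c)---the groups $H^0(Q(-1))$, $H^1(P(-1))$, $H^1(P)$ and $H^3(P)$ vanish, and $h^0(Q)\leq d^2/6$;
\newline
(d)---each of $P$ and $Q$ has a deformation over a smooth base with surjective Kodaira--Spencer map.
\end{lemma}
\begin{proof}
Part (a) follows from the regularity of $E_n(n)$. In case (i), part (b) follows from $H^1(E_1)=0$. In case (ii), $P^{\ast}(-3)$ is $0$-regular, hence so is
$P^{\ast}\otimes Q(-3)$, and this gives (b).

The vanishing statements in (c) are contained in \eqref{vanish}. In case (i), $h^0(Q)=d-6$. In case (ii),
$h^0(Q)=(n'+2)(2n'+3)/3+\varepsilon$ and $d\geq 2n'+12$. The inequality follows in both cases.

For (d), the mixed summands of $\End(P)$ and $\End(Q)$ are $E_1(\pm3)$, $E_n(\pm n)$ and $E_{n'}(\pm n')$. None of these has any $H^1$.
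So all first-order deformations come from the rank two summands, and these are unobstructed.
\end{proof}

\subsection{The Picard group}

For an injective map $\phi:P\rightarrow Q$, let $F=\det\phi\in S_d$ and $X=X_F$, and define $L$ by
\begin{equation}
\label{resol}
0\rightarrow P\stackrel{\phi}{\rightarrow}Q\rightarrow L\rightarrow 0 .
\end{equation}
The following statement is of the same kind as Ein's theorem \cite{Ein}. We include the standard argument.

\begin{lemma}
\label{picard}
For very general $\phi$, the surface $X$ is smooth, $L$ is a line bundle on $X$, and $H,L$ form a basis of $\Pic(X)$.
\end{lemma}
\begin{proof}
Let $\pi:\pp(Q)\rightarrow\pp^3$ be the bundle of rank one quotients, of dimension $r+2$. A map $\phi$ is the same as a section of the rank $r$ bundle
$G=\pi^{\ast}P^{\ast}\otimes\Oo_{\pp(Q)}(1)$. By Lemma \ref{props}(a), $G$ is a quotient of a sum of copies of the very ample line bundle
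$\pi^{\ast}\Oo(1)\otimes\Oo_{\pp(Q)}(1)$. So the zero locus $\pp(L)$ of a general section is a smooth surface. As $P^{\ast}\otimes Q$ is globally generated, and
corank two is a condition of codimension $4$, a general $\phi$ has corank at most one everywhere. Therefore $L$ is a line bundle on $X$, the zero locus maps
isomorphically to $X$, and $\Oo_{\pp(Q)}(1)$ restricts to $L$.

Sommese's Lefschetz theorem for the zero locus of a section of an ample bundle \cite{Sommese} \cite[\S 7.1]{Lazarsfeld} gives $H_i(\pp(Q),X;\zz)=0$ for $i\leq 2$.
Hence $H^2(\pp(Q),\zz)$ injects into $H^2(X,\zz)$ with torsion-free cokernel. Its image is $\zz H\oplus\zz L$.

It remains to see that the Picard number is two. The section $\phi$ defines a smooth very ample divisor $D_{\phi}$ in the $(2r+1)$-fold $\pp(G)$. This divisor is a
$\pp^{r-1}$-bundle over $X$ and a $\pp^{r-2}$-bundle over the rest of $\pp(Q)$. The usual decomposition of its cohomology (the Cayley trick) gives an isomorphism of local systems
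$$
H^{2r}(D_{\phi},\qq)/H^{2r}(\pp(G),\qq)\cong H^2(X,\qq)/H^2(\pp(Q),\qq).
$$
The left side is the vanishing cohomology, which is irreducible \cite[Chapter 3]{VoisinBook}. The classes which are algebraic for very general $\phi$ give a
sub-local system of the right side. It is a proper one because $p_g>0$, so it is zero.
\end{proof}

From now on $\phi$ is as in Lemma \ref{picard}. Write $L=\lambda+\mu H$ in rational cohomology, with $\lambda$ primitive.

\subsection{The co-obstructions}

All $\Ext$ groups are taken on $\pp^3$. By Serre duality the obstruction space $\Ext^2(L,L)$ is dual to $\Ext^1(L,L(-4))$. In the terminology of
\cite{MS}, the elements of the latter space are the {\em co-obstructions} of $L$.

\begin{proposition}
\label{component}
The space $\NL(\lambda)$ is smooth at $F$, and its germ there is a branch of a component $\Sigma$ of $\NL_d$. The very general surface of $\Sigma$ has Picard number two.
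In case (i) the codimension of $\Sigma$ is $p_g-m$. In case (ii) it is at most
$$
p_g-\tfrac43\,nn'(n+n'+1).
$$
\end{proposition}
\begin{proof}
By \eqref{resol}, the groups $\Ext^i(L,L(j))$ are the hypercohomology of the twists of the complex
$$
Q^{\ast}\otimes P\rightarrow\End(P)\oplus\End(Q)\rightarrow P^{\ast}\otimes Q,
$$
placed in degrees $-1,0,1$. Let $\Cc=[\Cc^0\rightarrow\Cc^1]$ be the subcomplex formed by the last two terms. We get exact sequences
\begin{equation}
\label{les}
H^i(Q^{\ast}\otimes P(j))\rightarrow\hh^i(\Cc(j))\rightarrow\Ext^i(L,L(j))\rightarrow H^{i+1}(Q^{\ast}\otimes P(j)).
\end{equation}
The space $\hh^1(\Cc)$ classifies first-order deformations of the triple $(P,Q,\phi)$, and its map to $\Ext^1(L,L)$ takes the cokernel.
This map is surjective, since $H^2(Q^{\ast}\otimes P)$ is dual to $H^1(P^{\ast}\otimes Q(-4))=0$.

Deform $P$ and $Q$ independently as in Lemma \ref{props}(d). By part (a) of that lemma, the maps between the deformed bundles form a vector bundle over the base.
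Let $B$ be the germ of its total space at $\phi$. Then $B$ is smooth, and its tangent space surjects onto $\hh^1(\Cc)$. Taking determinants gives a map
$B\rightarrow\NL(\lambda)$. If $G$ is tangent to $\NL(\lambda)$, then $L$ extends to a line bundle on $F+\epsilon G=0$. This is a first-order deformation of
the sheaf $L$ on $\pp^3$, with Fitting ideal $(F+\epsilon G)$. It comes from a tangent vector to $B$, whose image is therefore $G$ modulo $\cc F$. The direction $F$ is
obtained by rescaling $\phi$. So the smooth germ $B$ maps to $\NL(\lambda)$ surjectively on Zariski tangent spaces, which implies that $\NL(\lambda)$ is smooth at $F$.

Let $\Sigma\subset\NL_d$ be the irreducible subvariety having this germ as a branch. Suppose $\Sigma'\subset\NL_d$ is irreducible and contains $\Sigma$. A branch of
$\Sigma'$ at $F$ lies in some $\NL(\lambda')$, and $\lambda'$ is a multiple of $\lambda$ by Lemma \ref{picard}. Hence $\dim\Sigma'\leq\dim\Sigma$, and $\Sigma$ is a component.
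The Picard number of its very general surface is at most that of $X$, so it is two.

The nonzero local $\Ext$ sheaves of $L$ with itself are $\Oo_X$ and $\Oo_X(d)$, and neither has any $H^1$. This gives
$$
0\rightarrow\Ext^1(L,L)\rightarrow H^0(\Oo_X(d))\rightarrow H^2(\Oo_X)\rightarrow\Ext^2(L,L)\rightarrow 0 .
$$
The first term is $T_F\NL(\lambda)/\cc F$, so the codimension of $\Sigma$ is $p_g-\dim\Ext^1(L,L(-4))$.

By Lemma \ref{props}(a) and duality, $H^i(Q^{\ast}\otimes P(-4))=0$ for $i\leq 2$. Thus \eqref{les} identifies $\Ext^i(L,L(-4))$ with $\hh^i(\Cc(-4))$ for $i=0,1$.
Using $\Hom(L,L(-4))=0$ and Lemma \ref{props}(b), we find that the co-obstructions fit into an exact sequence
$$
0\rightarrow H^0(\Cc^0(-4))\rightarrow\Hom(P,Q(-4))\rightarrow\Ext^1(L,L(-4))\rightarrow H^1(\Cc^0(-4))\rightarrow 0 .
$$

In case (i), $\Hom(P,Q(-4))=0$ and
$$
H^1(\Cc^0(-4))=H^1(\End(E_1)(-4))\oplus H^1(E_1(-7))^m\oplus H^1(E_1(-1))^m .
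$$
The first summand is dual to $H^2(\End(E_1))=0$, the second vanishes by \eqref{vanish}, and $h^1(E_1(-1))=1$. So the space of co-obstructions has dimension $m$.

In case (ii), $H^0(\Cc^0(-4))=0$ by stability and \eqref{vanish}. Put $u=n+n'+1$. The space $\Hom(P,Q(-4))$ contains the sections of
$E_n\otimes E_{n'}(u-2)$. This bundle is $1$-regular, so it has no higher cohomology. By Riemann--Roch its space of sections has dimension
$$
\tfrac23(u^3-u)-2u\big(c_2(E_n)+c_2(E_{n'})\big)=\tfrac23u\big(u^2-1-n(n+2)-n'(n'+2)\big),
$$
which is $\tfrac43\,nn'u$.
\end{proof}

\section{Canonical curves and dimension estimates}

Keep the surface $X$ of Lemma \ref{picard}, of either type. Note that $d\geq 9$.

\begin{proposition}
\label{nosupport}
Every irreducible component of every canonical curve on $X$ is linearly equivalent to a multiple of $H$. In other words $F\notin Z_{d-4}$.
\end{proposition}
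\begin{proof}
Let $\Delta=\sum C_i$ be a canonical curve, with its irreducible components repeated according to multiplicity. Write $C_i=a_iL+b_iH$ with
$a_i,b_i\in\zz$. Then $\sum a_i=0$. Let $\alpha$ be the sum of the positive $a_i$, and suppose that $\alpha>0$.

First, no $a_i$ is equal to $\pm1$. Indeed, \eqref{resol} and Lemma \ref{props} give
\begin{equation}
\label{cohL}
H^0(L(-1))=0,\qquad H^2(L)=0,\qquad h^0(L)\leq d^2/6 .
\end{equation}
If $a_i=\pm1$, then either $D=C_i$ or $D=\Delta-C_i$ has class $L+jH$, with both $D$ and $\Delta-D$ effective. The first vanishing shows that $j\geq 0$.
Then $K_X-L$ is effective, which contradicts the second.

Next we show that $\alpha\leq 2$. Put $\delta=-\lambda^2$. We have $\chi(\Oo_X)=d(d^2-6d+11)/6$, and $\chi(L)\leq d^2/6$ by \eqref{cohL}. Riemann--Roch on $X$ gives
\begin{align*}
\delta&=2\chi(\Oo_X)+d\mu(\mu-d+4)-2\chi(L)\\
&\geq 2\chi(\Oo_X)-\frac{d(d-4)^2}{4}-\frac{d^2}{3}=\frac{d(d^2-4d-4)}{12}.
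\end{align*}
Let $\Delta_+$ be the sum of the $C_i$ with $a_i>0$, and $\Delta_-=\Delta-\Delta_+$. Their classes are $\pm\alpha\lambda+\beta_{\pm}H$, where
$\beta_{\pm}>0$ and $\beta_++\beta_-=d-4$. The line bundle $L$ is a quotient of $Q$. Dualizing \eqref{resol} shows that $L^{-1}(d-1)$ is a quotient of $P^{\ast}(-1)$.
So both are globally generated. Intersecting the first with $\Delta_+$ and the second with $\Delta_-$, we get
$$
\alpha\delta\leq d\mu\beta_+,\qquad\alpha\delta\leq d(d-1-\mu)\beta_- .
$$
Multiply these inequalities, and use $\mu(d-1-\mu)\leq(d-1)^2/4$ and $\beta_+\beta_-\leq(d-4)^2/4$. This gives $\alpha\delta\leq d(d-1)(d-4)/4$, and so
$$
\alpha\leq 3\,\frac{d^2-5d+4}{d^2-4d-4}<3
$$
because $d>8$.

The nonzero $a_i$ are therefore $2$ and $-2$. The subgroup generated by $H$ and the $C_i$ then contains $2L$ but not $L$.
Since $\Delta$ is cut out by a form of degree $d-4$, this contradicts the last statement of Proposition \ref{base}.
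\end{proof}

\subsection{When $d\geq 9$}

\begin{theorem}
\label{nine}
For every $d\geq 9$, the locus $\NL_d$ has a generically reduced special component $\Sigma$, of codimension $p_g-(d-8)$, on which the Green--Ciliberto conjecture fails.
Its very general surface has Picard number two. On its general surface, every irreducible component of every canonical curve is a complete intersection.
\end{theorem}
\begin{proof}
Take the component given by Proposition \ref{component} in case (i), with $m=d-8$. By Proposition \ref{nosupport} it has a point outside $Z_{d-4}$. By Lemma \ref{closed}
its general point is outside $Z_{d-4}$ too. Finally, a curve on a smooth surface in $\pp^3$ whose class is proportional to $H$ is a complete intersection, since $H$ is not divisible in the
Picard group and the surface is projectively normal.
\end{proof}

\subsection{When $d$ is large}

Let $\gamma(d)$ be the smallest codimension of a component of $\NL_d$ which is not contained in $Z_{d-4}$.

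\begin{theorem}
\label{large}
We have
$$
\frac{d^3}{1500}<\gamma(d)\leq\frac{d^3}{8}+O(d^2).
$$
The upper bound is given by generically reduced components whose very general surface has Picard number two.
\end{theorem}
\begin{proof}
The lower bound is Theorem \ref{small}. For the upper bound suppose $d\geq 20$, and choose $\varepsilon\in\{0,1\}$ with the parity of $d$.
Then $(d-6-3\varepsilon)/2$ is an integer $\geq 6$. Any such integer can be written as $n+n'$, where $(n,n')$ is one of
$$
(3,3),\ (3,4),\ (4,4),\ (3,6),\ (4,6),\ (4,7)
$$
plus a nonnegative multiple of $(3,3)$. This gives a pair of bundles of type (ii), with $n$ and $n'$ both equal to $d/4+O(1)$. The component of Proposition \ref{component} is
not contained in $Z_{d-4}$, by Proposition \ref{nosupport}. Its codimension is at most
$$
p_g-\tfrac43\,nn'(n+n'+1)=\frac{d^3}{6}-\frac{d^3}{24}+O(d^2).
$$
\end{proof}

We have not tried to optimize the constant $1/1500$.

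\begin{question}
Does $\gamma(d)/p_g$ tend to $3/4$? Does the Green--Ciliberto conjecture hold for $d\leq 8$?
\end{question}

\subsection{Appendix: growth of the Hilbert function}
\label{appendix}

Macaulay's theorem \cite{Macaulay} says that among the subspaces $T\subset S_d$ of a given dimension, the dimension of $T\cdot S_{j-d}$ is smallest when $T$ is spanned by the
largest monomials for the lexicographic order. We deduce the estimate \eqref{growth}.

\begin{lemma}
If $T\subset S_d$ has codimension $c\leq d^3/1500$, then for $j\geq d$ the codimension of $T\cdot S_{j-d}$ in $S_j$ is at most $c\,\big(j/(0.99\,d)\big)^2$.
\end{lemma}
\begin{proof}
We may assume that $T$ is a lexicographic segment, with $x_0$ the largest variable. Call a monomial {\em standard} if it is not in the ideal generated by $T$.
There is an integer $a\geq 0$ such that the monomials of degree $d$ with $x_0$-exponent less than $a$ are all standard, and those with exponent greater than $a$ are not. Then
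$$
c\geq\binom{d+3}{3}-\binom{d-a+3}{3}\geq\frac{d^3-(d-a)^3}{6},
$$
which forces $a\leq d/100$. A monomial of degree $j\geq d$ with $x_0$-exponent greater than $a$ has a divisor of degree $d$ with the same property, so it is not standard.

For $0\leq i\leq a$, let $g_i(t)$ be the number of monomials $w$ of degree $t$ in $x_1,x_2,x_3$ such that $x_0^iw$ is standard. Let each such $w$ of degree $t+1$ give to
each divisor $w/x_l$ a weight equal to the exponent of $x_l$ in $w$. Then $w$ gives out $t+1$ in total. Each monomial which receives some weight is counted by $g_i(t)$, and receives at most $t+3$.
Hence $(t+1)g_i(t+1)\leq(t+3)g_i(t)$, that is, $g_i(t)/\binom{t+2}{2}$ is nonincreasing. It follows that
$$
g_i(j-i)\leq g_i(d-i)\,\frac{(j-i+1)(j-i+2)}{(d-i+1)(d-i+2)}\leq g_i(d-i)\Big(\frac{j}{d-a}\Big)^2 .
$$
Summing over $i$ proves the lemma, since $\sum_ig_i(d-i)=c$.
\end{proof}

\end{document}
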